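# Non-computable filled Julia sets in two complex variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Braverman and Yampolsky proved that the filled Julia set of a one-variable polynomial can always be computed from its coefficients. We show that this fails in two variables, even when the coefficients are rational. More precisely, we construct a regular polynomial endomorphism of $\mathbb C^2$ defined over $\mathbb Q$ for which none of the following is computable: the filled Julia set, its volume, the Julia set, the support of the equilibrium measure, and the basin of an attracting fixed point. We also obtain a polynomial skew-product with non-computable filled Julia set, and a polynomial self-map of the real unit square, defined over $\mathbb Q$, which simulates a universal Turing machine. The starting point is the parabolic implosion of Astorg and Boc Thaler, which we interpret as a Euclidean division carried out on transit times.

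## 1. Introduction

A polynomial map $F:\mathbb C^2\to\mathbb C^2$ of degree $d\ge2$ is *regular* if it extends holomorphically to $\mathbb P^2$. Its *filled Julia set* $K$ is the compact set of points with bounded orbit; all other orbits tend to infinity. It is the zero set of the continuous plurisubharmonic function
$$G=\lim_{n\to\infty} d^{-n}\log^+\|F^n\|.$$
There are two Julia sets: the set $J_1\subset\mathbb C^2$ where the iterates are not normal as maps to $\mathbb P^2$, and the support $J_2$ of the equilibrium measure $(dd^cG)^2$. One has $J_2\subset J_1\cap K$ and $F^{-1}(J_2)=J_2$; see [BJ].

A closed set is *computable* if an algorithm, given a rational point and a precision, returns the distance from the point to the set with that precision. For compact sets, this means that pictures can be drawn with arbitrarily small Hausdorff error. An open set is called computable if its complement is.

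In one variable, Braverman and Yampolsky constructed non-computable Julia sets [BY1], including some with computable coefficients [BY2]. In these examples the undecidable information is written into a rotation number by an infinite construction. In the opposite direction, answering a question of Milnor, they proved that the *filled* Julia set of every polynomial is computable, given access to the coefficients [BY2]. The study of computability in several complex variables was begun by Boyd and Wolf [BW], who proved that $J_2$ is computable for Axiom A polynomial skew-products.

This leaves two basic questions. Are filled Julia sets still computable in higher dimension? And can a Julia set be non-computable when the map is given by finitely many integers? Products of one-variable examples settle neither question, and we know of no earlier non-computable Julia set with algebraic coefficients in any dimension. In this paper we answer both questions in $\mathbb C^2$.

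### 1.1. Collatz machines and parabolic implosion

Parabolic implosion was used in [ABDPR] to produce wandering Fatou components. Astorg and Boc Thaler [ABT] found a multiplicative form of it for skew-products tangent to the identity. An orbit that approaches the fixed point at time $n$ leaves at time $\lfloor\alpha n\rfloor$, at a position determined by the fractional part $\{\alpha n\}$. They take for $\alpha$ a Pisot number, so that this phase converges along a suitable sequence of times.

We take $\alpha$ rational instead. A passage near the fixed point is then a Euclidean division, in which the quotient is the exit time and the remainder is the exit position. Connecting several fixed points gives the following kind of device.

**Definition 1.1.** A *Collatz machine* consists of a finite set $S$ of working states, a disjoint finite set $H$ of final states, and, for each $s\in S$:

- a rational number $\alpha_s=a_s/b_s>1$ in lowest terms;
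- an integer $e_s\geq 0$;
- a map $\tau_s:\mathbb Z/b_s\mathbb Z\to(S\cup H)\setminus\{s\}$.

It acts on configurations $(s,n)\in S\times\mathbb N$ by
$$(s,n)\longmapsto\big(\tau_s(n),\ \lfloor\alpha_sn\rfloor+e_s\big),$$
and it stops when it reaches a final state.

The computational power of such iterations goes back to Minsky [Mi] and Conway [Co]. Koiran and Moore [KM] used them to build universal transcendental maps of the line.

**Theorem 1.2.** *There is a regular polynomial skew-product $P(z,w)=(p(z),q(z,w))$ whose filled Julia set is not computable, and whose coefficients lie in the field generated by the four numbers $\pi^2/(\ln\alpha)^2$, $\alpha\in\{2,3,\frac52,\frac53\}$.*

### 1.2. Maps with rational coefficients

In the parabolic setting, a rational $\alpha$ forces a transcendental coefficient. To work over $\mathbb Q$, we carry out the same division at a saddle with eigenvalues $2^{-a}$ and $2^{b}$, placed at the intersection of two invariant lines. The integer $n$ is now stored as a distance $2^{-n}$ to one of the lines. This leads to our main result.

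**Main Theorem.** *Let $\Sigma_1,\Sigma_2,\Sigma_3\subset\mathbb N$ be pairwise disjoint computably enumerable sets. There exist a regular polynomial endomorphism $F$ of $\mathbb C^2$ with rational coefficients, an attracting fixed point $o$ of $F$, and a computable sequence of closed bidisks $B_m$ with centers in $\mathbb Q^2$ and positive rational radii, such that:*

1. *if $m\in\Sigma_1$, then $B_m\cap K=\emptyset$;*
2. *if $m\in\Sigma_2$, then $B_m$ lies in the basin of $o$;*
3. *if $m\in\Sigma_3$, then $B_m\cap\mathbb R^2\subset J_2$;*
4. *for all other $m$, the bidisk $B_m$ lies in $K$ and avoids the basin of $o$, and its interior lies in a wandering Fatou component.*

**Corollary 1.3.** *There is a regular polynomial endomorphism of $\mathbb C^2$ with rational coefficients for which $K$, $J_1$, $J_2$ and the basin of an attracting fixed point are all non-computable. Moreover, the Lebesgue measure of $K$ is a non-computable real number.*

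By [BY2], two is the smallest dimension in which $K$ can be non-computable.

Several ingredients have precedents. The multiplication of transit times at saddles is familiar from Bowen's heteroclinic attractor [Ta]. Long hyperbolic passages followed by critical contraction appear in [CV] and [PV]. Item (3) uses a blender in the sense of [BD], as Dujardin [Du] and Taflin [Tf] did in their work on $J_2$. Finally, the use of a high power of a polynomial to place the Julia set near a lemniscate is borrowed from one-variable dynamics [LY].

### 1.3. Polynomial self-maps of the square

Moore [Mo] conjectured that an analytic map of a compact space cannot simulate a universal Turing machine. Cardona, Miranda and Peralta-Salas [CMP] gave a counterexample on the sphere of dimension $17$. On the disk, Cotler and Rezchikov [CR] constructed a $C^\infty$ example in which configurations are coded by sets with interior. Graça and Zhong [GZ] found a non-computable basin for a transcendental analytic map of $\mathbb R^3$, coding configurations by an unbounded set. For recent undecidability results on polynomial systems in higher dimension, see [Be, Hi, Ko]. For another notion of universality, involving specially chosen real parameters of the logistic family, see [RY].

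Our construction is at once polynomial, rational, planar and compact.

**Theorem 1.4.** *Let $\Sigma\subset\mathbb N$ be computably enumerable. There exist a polynomial map $F:[0,1]^2\to[0,1]^2$ with rational coefficients, an open rational square $U$ which contains an attracting fixed point and lies in its basin, and a computable sequence of non-degenerate rational rectangles $R_m$ with the following property. If $m\in\Sigma$, every orbit starting in $R_m$ enters $U$. If $m\notin\Sigma$, none does.*

Our maps are not invertible, and we do not estimate their degrees. The encoding is explicit but inefficient, so we make no claim about the complexity-bounded notion of simulation in [CR].

### Structure of the paper

In Section 2 we set up the machines and deduce Theorem 1.2 from [ABT]. In Section 3 we define a piecewise affine model with saddles and control the errors made by its polynomial approximations. The Main Theorem is proved in Section 4. Sections 5 and 6 contain the proofs of Corollary 1.3 and Theorem 1.4.

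## 2. Collatz machines and skew-products

### 2.1. Preliminaries

**Lemma 2.1.** *Let $\Sigma_1,\Sigma_2,\Sigma_3$ be pairwise disjoint computably enumerable sets. There is a Collatz machine with $H=\{t_1,t_2,t_3\}$, with all $\alpha_s\in\{2,3,\frac52,\frac53\}$, and with a state $s_0$ such that for all $m,k\ge0$, the run from $(s_0,2^{2^m}5^k)$ stops in $t_i$ if $m\in\Sigma_i$, and is infinite if $m\notin\Sigma_1\cup\Sigma_2\cup\Sigma_3$. The integer $n$ strictly increases along these runs.*

*Proof.* Consider programs with two registers and two kinds of instructions: add one to a register and jump; or test a register, subtract one if it is nonzero, and jump according to the outcome. By Minsky's theorem [Mi, §14.1], for each partial recursive function $f$ there is such a program which, started at $(2^m,0)$, stops exactly when $f(m)$ is defined, and then holds $(2^{f(m)},0)$. Take $f=i$ on $\Sigma_i$, undefined elsewhere. Finitely many further tests make the program stop at the label $t_i$.

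Represent the register contents $(i,j)$ by any integer $n=2^i3^j5^k$. Let $\ell\in\{2,3\}$ be the prime attached to the register being used. An addition is a state with $\alpha=\ell$ and $e=0$. A test is a state with $\alpha=5/\ell$ and $e=0$. If $\ell$ divides $n$, this state performs the subtraction. Otherwise, let $r$ be the remainder of $5n$ modulo $\ell$, and pass to an auxiliary state with $\alpha=\ell$ and $e=r$. This produces $\ell\lfloor5n/\ell\rfloor+r=5n$, which represents the original contents.

Alternating between two copies of each working state ensures that $\tau_s$ omits $s$. Finally, $\lfloor\alpha_sn\rfloor>n$ for $n\geq 2$. ∎

Two elementary observations will be used repeatedly.

**Remark 2.2.** Let $C$ be a closed set, and let $\zeta_m$ and $r_m>0$ be computable sequences of rational points and rational numbers. Suppose that for each $m$, either $\zeta_m\in C$ or $\operatorname{dist}(\zeta_m,C)\ge r_m$. If $C$ is computable, then $\{m:\zeta_m\in C\}$ is decidable: compute the distance within $r_m/3$.

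**Remark 2.3.** In the theorems of Runge and Oka–Weil, data that are symmetric under complex conjugation can be approximated by polynomials with rational coefficients, while finitely many rational jets at rational points are matched exactly. Indeed, symmetrize an approximant, correct the jets by a small interpolation polynomial, and use the density of rational points in an affine subspace defined over $\mathbb Q$. The same applies to prescribed values in the $C^1$ Weierstrass theorem.

### 2.2. The implosion formula

Let $\alpha>1$ be rational and put $\kappa(\alpha)=\frac14+\pi^2/(\ln\alpha)^2$. Consider a polynomial skew-product $P=(p,q)$ with
$$
\begin{aligned}
p(z)&=z-z^2+z^3+O(z^4),\\
q(z,w)&=w+w^2+w^3+\kappa(\alpha)(z^2-2z^3)+O(\|(z,w)\|^4).
\end{aligned}\tag{2.1}
$$
Write $q_0=q(0,\cdot)$. Let $\phi_p$ and $\phi$ be the incoming Fatou coordinates of $p$ and $q_0$, normalized by $\phi_p(z)=1/z+o(1)$ and $\phi(w)=-1/w+o(1)$. Let $\psi$ be the entire outgoing parametrization of $q_0$. It satisfies $\psi(W+1)=q_0(\psi(W))$, and $-1/\psi(W)=W+o(1)$ as $\operatorname{Re}W\to-\infty$.

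**Theorem 2.4** (Astorg–Boc Thaler). *For each $e\in\mathbb Z$, as $n\to\infty$,*
$$P^{\lfloor\alpha n\rfloor-n+e}\big(p^n(z),w\big)=\Big(0,\ \psi\big(\alpha\phi(w)+(1-\alpha)\phi_p(z)+e-\{\alpha n\}\big)\Big)+o(1),$$
*uniformly on compact subsets of the product of the parabolic basins of $p$ and $q_0$.*

For $e=0$, this is the Main Theorem of [ABT] in the form proved in §4.4 there. In their notation, (2.1) has $a=b_{0,3}=1$ and $b_{3,0}=-2b$, so that their constants $\beta_0$ and $\Gamma$ vanish. The case $e>0$ follows by applying $P$. For $e<0$, replace $(n,z,e)$ by $(n-\ell,\,p^\ell(z),\,e+(\alpha-1)\ell)$, where $\ell$ is a large multiple of the denominator of $\alpha$.

### 2.3. Proof of Theorem 1.2

Take the machine of Lemma 2.1 with $\Sigma_1$ undecidable and $\Sigma_2=\Sigma_3=\emptyset$. Fix an integer $Z_0\ge3$ so large that
$$V_s:=2\alpha_s+(1-\alpha_s)Z_0+e_s-1\le-2\qquad\text{for all }s\in S.$$
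Choose distinct multiples $c_s$ of $3$, and use the coordinate $W_s=-1/(w-c_s)$ near $c_s$.

**The model.** Let $E_s$ be the complement, in the $W_s$-sphere, of the open disk with diameter $(V_s-\frac45,1)$. For $\theta\in\frac1{b_s}\mathbb Z\cap[0,1)$, let
$$E_{s,\theta}=\{|W_s-(V_s-\theta)|\le\tfrac1{20}\}.$$
Since $b_s\le3$, all these sets are pairwise disjoint closed disks in the $w$-plane, and those with index $s$ lie in $\{|w-c_s|\le1\}$. Fix an integer $R$ such that all of them lie in $\{|w|<R\}$.

On $E_s$, the model is the Möbius map $W_s\mapsto W_s+1$, whose pole lies outside $E_s$. The phase $\theta=\{\alpha_sn\}$ determines $n$ modulo $b_s$, hence the next state $t=\tau_s(n)$. On $E_{s,\theta}$, the model is the constant $c_t-\frac12$ if $t\in S$, and the constant $3R$ if $t\in H$.

**The map.** Fix a small $\varepsilon>0$. By Runge's theorem and Remark 2.3, some $q_*\in\mathbb Q[w]$ is $\varepsilon$-close to the model and has the same $3$-jet at each $c_s$. Choose a polynomial $\beta$, over the field in the statement, with $\beta(c_s)=\kappa(\alpha_s)$ and $\beta'(c_s)=0$. For a large integer $\nu$, put $d=4|S|+\nu$ and
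$$p(z)=\sum_{j=1}^d(-1)^{j-1}z^j,\qquad q(z,w)=q_*(w)+\Big(\frac wR\Big)^\nu\prod_{s\in S}(w-c_s)^4+\beta(w)(z^2-2z^3).$$
For $\nu$ large, the following hold:

- $P$ is regular of degree $d$ and has the form (2.1) at each point $(0,c_s)$, with $\alpha=\alpha_s$;
- $q_0$ is $2\varepsilon$-close to the model;
- $|p(z)-z/(1+z)|\le\varepsilon|z|^4$ for $|z|\le\frac12$;
- $|q(z,w)|\ge2|w|$ for $|z|\le1$ and $|w|\ge2R$.

By the maximum principle, $q_0$ differs from the model by $O(\varepsilon|w-c_s|^4)$ on $E_s$. Hence it acts there by $W\mapsto W+1+O(\varepsilon/|W|^2)$. The same estimate holds for $p$ in the coordinate $1/z$ when $\operatorname{Re}(1/z)\ge2$.

The disk $E_s$ contains the half-planes $\operatorname{Re}W_s\ge1$ and $\operatorname{Re}W_s\le V_s-\frac45$. Summing the errors along orbits, and writing $\phi_s,\psi_s$ for the maps $\phi,\psi$ at $c_s$, we obtain
$$
\begin{aligned}
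&1/p^n(z)=1/z+n+O(\varepsilon),\quad \phi_p(z)=1/z+O(\varepsilon)&&\text{if }\operatorname{Re}(1/z)\ge2,\\
&\phi_s=W_s+O(\varepsilon)&&\text{if }\operatorname{Re}W_s\ge\tfrac32,\\
&W_s(\psi_s(W))=W+O(\varepsilon)&&\text{if }\operatorname{Re}W\le V_s+\tfrac1{10}.
\end{aligned}\tag{2.2}
$$
For the last line, write $\psi_s(W)=q_0^k(\psi_s(W-k))$ with $k$ large. Every point of this orbit except the last has real part at most $V_s-\frac9{10}+O(\varepsilon)$, and so lies in $E_s$. The constants in (2.2) depend only on the model.

**The simulation.** Put $\Delta=\{|1/z-Z_0|\le\frac1{200}\}$ and $\Delta_s=\{|W_s-2|\le\frac1{200}\}$. Let $(s,n)\mapsto(t,n')$ be a step of the machine, and let $\theta=\{\alpha_sn\}$.

Apply Theorem 2.4 on $\Delta\times\Delta_s$ with $e=e_s-1$. Since $2\alpha_s-1\le5$, the argument of $\psi_s$ is within $\frac1{40}+O(\varepsilon)$ of $V_s-\theta$. By (2.2), if $\varepsilon$ is small and $n$ is large, the second coordinate of $P^{n'-n-1}(p^n(z),w)$ lies in $E_{s,\theta}$. One more iteration shows that there is $n_0$ such that, for $n\ge n_0$ and $t\in S$,
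$$P^{n'-n}\big(p^n(\Delta)\times\Delta_s\big)\subset p^{n'}(\Delta)\times\Delta_t.$$
If $t\in H$, the image lies in $p^{n'}(\Delta)\times\{|w|>2R\}$ and escapes.

Fix $k$ with $5^k\ge n_0$, and let $n=2^{2^m}5^k$. The set $p^n(\Delta)\times\Delta_{s_0}$ avoids $K$ if $m\in\Sigma_1$. Otherwise its orbits have bounded subsequences, so it lies in $K$.

By (2.2) and Rouché's theorem, $p^n(\Delta)$ contains $\{|1/z-Z_0-n|\le\frac1{400}\}$. Thus $p^n(\Delta)\times\Delta_{s_0}$ contains a ball of computable radius about $(\frac1{Z_0+n},c_{s_0}-\frac12)$. By Remark 2.2, $K$ is not computable. ∎

## 3. Saddles and control of the errors

Fix a machine as in Lemma 2.1. In this section $\mathbb K$ is either $\mathbb R$ or $\mathbb C$.

### 3.1. The model map

Let $b=\max b_s$. For $s\in S\cup H$, choose distinct positive multiples $c_s$ of $2^{b+3}$, and put
$$D_s=\{|x-c_s|\le\tfrac32\},\qquad D_{s,j}=\{|x-c_s-2^j|\le2^j/8\}\quad(1\le j\le b).$$
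These closed disks are pairwise disjoint. Let $Y$ be their union. Fix three target points
$$\omega_1=(-10,-10),\qquad\omega_2=(c_{t_2},c_{t_2}),\qquad\omega_3=(\tfrac12,0).$$

For $s\in S$, $t\in(S\cup H)\setminus\{s\}$ and $0\le r<b_s$, define a map $F_0$ as follows.

- **(M1)** On $D_s\times D_s$: $\ (c_s+u,c_s+v)\mapsto(c_s+2^{-a_s}u,\ c_s+2^{b_s}v)$.
- **(M2)** On $D_s\times D_{s,b_s-r}$: $\ (c_s+u,y)\mapsto(c_s+2^{a_s-\lfloor\alpha_sr\rfloor-e_s}u,\ c_{\tau_s(r)}+1)$.
- **(M3)** On $D_s\times D_t$: $\ (c_s+u,c_t+v)\mapsto(c_s+2u,\ c_t+v/2)$.
- **(M4)** On $D_{s,1}\times D_t$: $\ (x,c_t+v)\mapsto(c_t+1,\ c_t+2v)$ if $t\in S$, and $F_0\equiv\omega_i$ if $t=t_i$.
- **(M5)** On $D_{t_2}\times D_{t_2}$: $\ F_0\equiv\omega_2$.

The saddle (M1) performs the division, and (M2) reads the remainder. The saddle (M3) then transfers the orbit from the vertical line of $s$ to the horizontal line of the next state.

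Let $X$ be the union of these pairwise disjoint bidisks, and let $A(x)=\prod_{s\in S}(x-c_s)$. Wherever it is defined, $F_0$ preserves the lines $x=c_s$ and $y=c_s$ for $s\in S$. Therefore
$$F_0(x,y)=\big(x+A(x)g_0(x,y),\ y+A(y)h_0(x,y)\big),$$
where $g_0,h_0$ are holomorphic near $X$. On each bidisk they are rational functions over $\mathbb Q$. We call the points $(c_s,c_t)$, with $s\in S$ and $t\in S\cup H$, the *nodes*.

**Definition 3.1.** A map
$$F(x,y)=\big(x+A(x)g(x,y),\ y+A(y)h(x,y)\big),\qquad g,h\in\mathbb R[x,y],\tag{3.1}$$
is *$\varepsilon$-adapted over $\mathbb K$* if $(g,h)$ equals $(g_0,h_0)$ at the nodes and is $\varepsilon$-close to it in the $C^1$ norm on $X\cap\mathbb K^2$.

For such a map,
$$F-F_0=\big(O(\varepsilon|A(x)|),\,O(\varepsilon|A(y)|)\big)\quad\text{on }X\cap\mathbb K^2.\tag{3.2}$$
On the bidisks (M1) and (M3), which are centered at nodes, both errors gain a further factor $|u|+|v|$.

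### 3.2. Passing a saddle

**Lemma 3.2.** *Let $0<\lambda\le\frac12$ and $\mu\ge2$. Let $(u,v)\mapsto(u',v')$ be a map from $Q=\{|u|,|v|\le\frac32\}\subset\mathbb K^2$ to $\mathbb K^2$ such that*
$$|u'-\lambda u|\le\varepsilon(|u|+|v|),\qquad|v'-\mu v|\le\varepsilon|v|(|u|+|v|).$$
*Let $(u_0,v_0)\in Q$ and $k\geq 0$ satisfy $\mu^k|v_0|\le\frac54$. If $\varepsilon$ is small, the iterates $(u_j,v_j)$ lie in $Q$ for $j\le k$, and*
$$|u_{k+1}|\le\tfrac32,\qquad v_{k+1}=\mu^{k+1}v_0(1+O(\varepsilon)).$$
*If moreover $|u'-\lambda u|\le\varepsilon|u|(|u|+|v|)$ on $Q$, then $u_{k+1}=\lambda^{k+1}u_0(1+O(\varepsilon))$. The constants and the bound on $\varepsilon$ depend only on $\lambda$ and $\mu$.*

*Proof.* Take $\varepsilon\le\frac16$, and suppose that the iterates up to time $j\le k$ lie in $Q$. For $i\le j$,
$$|v_{i+1}|\ge\tfrac32|v_i|,\qquad|u_{i+1}|\le\tfrac34|u_i|+\varepsilon|v_i|.$$
Hence $\sum_{i\le j}|v_i|\le\frac92$, $\sum_{i\le j}|u_i|\le9$, and $|u_{j+1}|\le\frac32$. It follows that
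$$v_{j+1}=\mu^{j+1}v_0\prod_{i\le j}\Big(1+O\big(\varepsilon(|u_i|+|v_i|)\big)\Big)=\mu^{j+1}v_0(1+O(\varepsilon)).$$
If $j<k$, this gives $|v_{j+1}|\le\frac32$, so the induction continues. Under the additional hypothesis, the same product estimate applies to $u$. ∎

### 3.3. One step of the machine

We code the configuration $(s,n)$ by the box
$$B(s,n)=\big\{(x,y)\in\mathbb K^2:\ |x-c_s-1|\le\tfrac1{16},\ \ |2^n(y-c_s)-1|\le\tfrac1{16}\big\}.$$
Let $\frac12B(s,n)$ be the concentric box with half the radii.

**Proposition 3.3.** *Let $F$ be $\varepsilon$-adapted over $\mathbb K$, with $\varepsilon$ sufficiently small. Let $(s,n)\mapsto(t,n')$ be a step of the machine, and let $N=\lfloor n/b_s\rfloor+n'+4$. Then $F^j(B(s,n))$ lies in the bidisks (M1)–(M4) for $0\le j<N$, and:*

1. *if $t\in S$, then $F^N(B(s,n))\subset\frac12B(t,n')$;*
2. *if $t=t_i$, then $F^N(B(s,n))$ is within $O(\varepsilon)$ of $\omega_i$.*

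*The constants and the bound on $\varepsilon$ depend only on the model, not on $n$.*

*Proof.* Write $n=b_sk+r$ with $0\le r<b_s$. A point of $B(s,n)$ has the form $(c_s+u,\,c_s+2^{-n}v)$ with $|u-1|,|v-1|\le\frac1{16}$. We follow it through the four pieces.

*The first saddle.* Both conclusions of Lemma 3.2 apply to (M1), since $2^{b_sk}\,2^{-n}|v|\le\frac{17}{16}$. After $k+1$ iterations,
$$x-c_s=2^{-a_s(k+1)}u\,(1+O(\varepsilon)),\qquad y-c_s=2^{b_s-r}v\,(1+O(\varepsilon)).$$
This point lies in $D_s\times D_{s,b_s-r}$.

*Reading the remainder.* We have $n'=a_sk+\lfloor\alpha_sr\rfloor+e_s$. By (M2) and (3.2), the next point satisfies
$$x-c_s=2^{-n'}u\,(1+O(\varepsilon)),\qquad y-c_t=1+O(\varepsilon).$$

*The second saddle.* Apply Lemma 3.2 to (M3), with the coordinates exchanged. After $n'+1$ iterations, $x-c_s=2u(1+O(\varepsilon))$ and $y\in D_t$. The point is therefore in $D_{s,1}\times D_t$. If $t\in S$, then $A(c_t)=0$, so the last part of the lemma also gives $y-c_t=2^{-n'-1}(1+O(\varepsilon))$.

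*Arrival.* If $t=t_i$, item (2) follows from (M4) and (3.2). If $t\in S$, these give
$$x-c_t=1+O(\varepsilon),\qquad y-c_t=2^{-n'}(1+O(\varepsilon)).$$
The initial errors $u-1$ and $v-1$ no longer appear in the main terms, and item (1) follows. ∎

**Remark 3.4.** On the bidisk (M5), $F$ is $C^1$-close to the constant map onto the center. It is thus a contraction of this bidisk into its interior. We denote its attracting fixed point by $o$.

## 4. Proof of the Main Theorem

We now take $\mathbb K=\mathbb C$. The delicate item is (3). A long computation shrinks a box by an amount that we cannot predict, and $J_2$ has empty interior. We get around this by arranging that $J_2$ contains a real annulus.

### 4.1. A real annulus

Identify $\mathcal A=(\mathbb R/2\pi\mathbb Z)\times[-2,2]$ with a subset of $(-1,1)^2$ by
$$(\theta,\sigma)\mapsto\tfrac{3+\sigma}6(\cos\theta,\sin\theta).$$
The point $\omega_3$ lies in its interior. Call $\{|\sigma|\le\frac14\}$ the *central band*, and put
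$$\Phi(\theta,\sigma)=\big(10^6\theta,\ \sin(\theta+100\sigma)\big).$$

**Lemma 4.1.** *There is a $C^1$-open neighborhood $\mathcal U$ of $\Phi$ such that every $f\in\mathcal U$ maps $\mathcal A$ into itself and has the following properties.*

1. *It has a fixed point $\xi$ in $\{|\sigma|<\frac18\}$ with $\|Df(\xi)^{-1}\|\le\frac1{10}$ in the Euclidean norm of $\mathbb R^2$.*
2. *If a closed set $\Lambda\subset\mathcal A$ meets the central band and $f^{-1}(\Lambda)\subset\Lambda$, then $\Lambda=\mathcal A$.*

*Proof.* With $c=\cos(\theta+100\sigma)$, we have
$$D\Phi=\begin{pmatrix}10^6&0\\c&100c\end{pmatrix},\qquad D\Phi^{-1}=\begin{pmatrix}10^{-6}&0\\-10^{-8}&1/(100c)\end{pmatrix}\quad(c\neq0).$$
The point $(0,0)$ is a repelling fixed point of $\Phi$. There, the embedding changes operator norms by a factor of at most $3$. This gives (1).

For (2), use the flat metric in $(\theta,\sigma)$. If $\mathcal U$ is small, every $f\in\mathcal U$ satisfies:

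- **(a)** $Df$ sends vectors of slope at most $1$ to vectors of slope at most $10^{-3}$, and at least doubles their $\theta$-component;
- **(b)** if $f(z)\in\{|\sigma|\le\frac12\}$, then $Df(z)$ is invertible and $\|Df(z)^{-1}\|\le\frac1{50}$;
- **(c)** points where $\sin(\theta+100\sigma)=0$ are sent into $\{|\sigma|\le\frac18\}$.

A *long arc* is a $C^1$ graph of slope at most $10^{-3}$ over a $\theta$-interval of length $4$. Along a long arc, $\theta+100\sigma$ increases by at least $3.6>\pi$. So by (a) and (c), the image of a long arc contains a long arc lying in the central band.

Let $I\subset\mathcal A$ be any non-trivial segment on which $\sigma$ is constant. By (a), some iterate of $I$ contains a long arc. Hence there are an integer $j$ and long arcs $\gamma_i$ in the central band with $\gamma_0\subset f^j(I)$ and $\gamma_{i+1}\subset f(\gamma_i)$. By compactness, some $z\in\gamma_0$ has its whole forward orbit in the band.

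Join $f^i(z)$ to a point of $\Lambda$ by a path in the band of length at most $4$. By (b), this path lifts under $f$ to a path from $f^{i-1}(z)$ of length at most $4/50$. The lift starts in the band, so it stays in $\{|\sigma|\le\frac12\}$ and can be lifted again. After $i$ lifts we find a point of $\Lambda$ within $4\cdot50^{-i}$ of $z$.

Thus $z\in\Lambda$, and so $I$ meets $\Lambda$. Since $I$ was arbitrary, the closed set $\Lambda$ is dense. ∎

By the Weierstrass theorem, choose a real polynomial map $\Psi$ with $\Psi|_{\mathcal A}\in\mathcal U$. Let $\xi=(\xi_1,\xi_2)\in\mathbb R^2$ be its fixed point from (1), and let $M=D\Psi(\xi)$. Fix $0<\rho<\frac1{100}$ such that
$$\|\mathrm{Id}-M^{-1}D\Psi\|<\tfrac14\quad\text{on the closed ball }\overline{\mathbb B}(\xi,\rho)\subset\mathbb C^2.\tag{4.1}$$
The real points of this ball lie in the central band.

Let $Y_0\subset\mathbb C$ be the closed $\rho$-neighborhood of $[-1,1]$. It is disjoint from $Y$, and $Y_0^2$ contains both $\mathcal A$ and $\overline{\mathbb B}(\xi,\rho)$. Extend the model $F_0$ to $(Y\cup Y_0)^2$ by $\Psi$ on $Y_0^2$, and by the identity on the components where it was not yet defined. Since $A$ has no zero on $Y_0$, the functions $g_0,h_0$ are holomorphic near $(Y\cup Y_0)^2$.

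This set is polynomially convex, because $Y\cup Y_0$ has connected complement. By the Oka–Weil theorem on a slightly larger product, and by Remark 2.3, there are $g,h\in\mathbb Q[x,y]$ which agree with $g_0,h_0$ at the nodes and are arbitrarily $C^1$-close to them on $(Y\cup Y_0)^2$. Let $F_*$ be the corresponding map (3.1).

### 4.2. Extending to the projective plane

By Runge's theorem, choose $T\in\mathbb Q[x]$ such that:

- $|T|<1$ on $Y\cup Y_0$;
- $|T|>2$ at the points $\xi_1\pm2i\rho$ and $\xi_2\pm2i\rho$, and on the disk $\{|x+10|\le1\}$.

Let $\ell=\deg T$, and put
$$F_\nu=F_*+\big(A(x)T(x)^\nu,\ A(y)T(y)^\nu\big)-\big(A(x)\,I_\nu(x),\ A(y)\,I_\nu(y)\big).$$
Here $I_\nu\in\mathbb Q[x]$ is the Lagrange polynomial that agrees with $T^\nu$ at the points $c_s$, $s\in S\cup H$. Its degree is bounded and its coefficients tend to $0$.

The map $F_\nu$ has the form (3.1) and rational coefficients. Its pair $(g,h)$ has the same values at the nodes as that of $F_*$, and converges to it in $C^1$ on $(Y\cup Y_0)^2$. For large $\nu$, the highest homogeneous part of $F_\nu$ is a nonzero multiple of $(x^d,y^d)$, where $d=|S|+\ell\nu$. Hence $F_\nu$ is regular.

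**Lemma 4.2.** *As $\nu\to\infty$, the Green function $G_\nu$ of $F_\nu$ converges uniformly on $\mathbb C^2$ to*
$$L(x,y)=\tfrac1\ell\log\max\big(1,|T(x)|,|T(y)|\big).$$

*Proof.* All constants below are independent of $\nu$. The function $e^L$ is comparable to $\max(1,\|(x,y)\|)$. Also
$$|A|\le C\max(1,|T|)^{|S|/\ell}\ \text{ on }\mathbb C,\qquad|A|\ge C^{-1}|T|^{|S|/\ell}\ \text{ on }\{|T|\ge1\},$$
where the second bound holds because the zeros of $A$ lie in $\{|T|<1\}$.

Consequently the term $(A(x)T(x)^\nu,A(y)T(y)^\nu)$ has norm at most $Ce^{dL}$ everywhere, and at least $C^{-1}e^{dL}$ where $L>0$. The remaining terms of $F_\nu$ are bounded by $Ce^{d_*L}$ for a fixed $d_*$.

For $d\ge d_*$ we get $L\circ F_\nu\le dL+C'$. Since $G_\nu=\lim d^{-n}L\circ F_\nu^n$, this gives $G_\nu\le L+C'/(d-1)$.

Now fix $\eta>0$. For large $\nu$, the main term dominates on $\{L\ge\eta\}$, so that $L\circ F_\nu\ge dL-C'$ there. Once $(d-1)\eta\ge C'$, we obtain
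$$L\circ F_\nu-\eta\ge d\,(L-\eta)\quad\text{on }\{L\ge\eta\}.$$
This set is therefore forward invariant, and $G_\nu\ge L-\eta$ on it. Elsewhere the same inequality holds because $G_\nu\ge0$. ∎

**Proposition 4.3.** *If $F_*$ is close enough to the model and $\nu$ is then large enough, the map $F=F_\nu$ satisfies $\mathcal A\subset J_2$, and the closed unit bidisk about $\omega_1$ avoids $K$.*

*Proof.* On that bidisk $L\ge(\log2)/\ell$, so the second claim follows from Lemma 4.2.

The Monge–Ampère operator is continuous under uniform convergence [BT], so $(dd^cG_\nu)^2\to(dd^cL)^2$ weakly. The limit is a positive multiple of the pullback, under the finite map $(x,y)\mapsto(T(x),T(y))$, of the Haar measure on the unit torus. Its support is thus $\{|T(x)|=|T(y)|=1\}$.

Each segment $[\xi_j,\xi_j+2i\rho]$ contains a point where $|T|=1$. So this support meets the open ball $\mathbb B(\xi,3\rho)$. For large $\nu$, the same is true of $J_2$.

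We may assume that $F|_{\mathcal A}\in\mathcal U$, that $\|F(\xi)-\xi\|\le\rho$, and that (4.1) holds with $DF$ in place of $D\Psi$. For $\zeta\in\overline{\mathbb B}(\xi,3\rho)$, consider the map
$$z\mapsto z-M^{-1}(F(z)-\zeta)$$
on $\overline{\mathbb B}(\xi,\rho)$. It is $\frac14$-Lipschitz and moves $\xi$ by at most $\frac25\rho$. It therefore has a unique fixed point $\chi(\zeta)$ in this ball.

The map $\chi$ is an inverse branch of $F$, is $\frac2{15}$-Lipschitz, and commutes with complex conjugation. Its unique fixed point is thus real, and lies in the central band. This point is the limit of $\chi^n(\zeta)$ for $\zeta\in J_2\cap\mathbb B(\xi,3\rho)$, so it belongs to $J_2$. We conclude by applying Lemma 4.1(2) to $\Lambda=J_2\cap\mathcal A$. ∎

### 4.3. Conclusion

Choose $\varepsilon$ small, then $F_*$ close to the model, and finally $\nu$ large. The map $F=F_\nu$ is then $\varepsilon$-adapted and satisfies Proposition 4.3. Put
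$$B_m=B\big(s_0,2^{2^m}\big).$$

If $m\in\Sigma_i$, then by Lemma 2.1 and Proposition 3.3 some iterate of $B_m$ is within $O(\varepsilon)$ of $\omega_i$. Item (1) follows from Proposition 4.3, and item (2) from Remark 3.4. For item (3), the map $F$ is real, so the real points of $B_m$ land in $\mathcal A\subset J_2$. They belong to $J_2$ by backward invariance.

In the remaining case the run $(s_j,n_j)$ is infinite, and $n_j\to\infty$. The orbit of $B_m$ stays in the bidisks (M1)–(M4). Hence $B_m$ lies in $K$ and avoids the basin of $o$, and its interior lies in a Fatou component $\Omega$.

It remains to show that $\Omega$ wanders. Let $N_j$ be the times given by Proposition 3.3, so that $F^{N_j}(B_m)\subset B(s_j,n_j)$. Each transition sends a box into half of the next one. It therefore contracts the Kobayashi metrics of the open boxes by a uniform factor less than $1$. Passing to a subsequence, we may assume that $s_j=s$ is constant and that $F^{N_j}$ converges on the interior of $B_m$ to a constant
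$$\zeta=(c_s+u,c_s),\qquad|u-1|\le\tfrac1{16}.$$
The disk $D_s\times\{c_s\}$ is forward invariant, and $F$ multiplies $|x-c_s|$ by at most $\frac34$ on it. Thus $\zeta$ is not periodic.

Suppose that some $F^k(\Omega)$ lies in a Fatou component $\Omega'$ with $F^p(\Omega')\subset\Omega'$, where $p\geq 1$. Since $F$ is open, normality and the identity principle give $F^{N_j-k}\to\zeta$ on all of $\Omega'$. For $z\in\Omega'$ we then get
$$F^p(\zeta)=\lim_jF^{N_j-k}(F^p(z))=\zeta,$$
a contradiction. This proves (4) and completes the proof of the Main Theorem. ∎

## 5. Proof of Corollary 1.3

Let $\Sigma$ be computably enumerable and undecidable. Apply the Main Theorem with $\Sigma_i=\{3m+i:m\in\Sigma\}$. We obtain three alternatives:

- $B_{3m+1}$ avoids $K$ if $m\in\Sigma$, and lies in $K$ otherwise.
- $B_{3m+2}$ lies in the basin of $o$ if $m\in\Sigma$, and avoids it otherwise.
- The center of $B_{3m+3}$ lies in $J_2\subset J_1$ if $m\in\Sigma$. Otherwise the interior of $B_{3m+3}$ avoids $J_1$, and hence $J_2$.

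By Remark 2.2, none of the four sets is computable.

For the volume, fix a rational $R$ with $K\subset\{\|z\|\le R\}$, and put
$$K_j=\{z:\|F^i(z)\|\le R\text{ for }0\le i\le j\}.$$
These compact semialgebraic sets are defined over $\mathbb Q$ and decrease to $K$. Using Tarski's decision procedure to count the dyadic cubes that meet $K_j$, we can compute upper bounds converging to $\operatorname{vol}K_j$.

Suppose that $\operatorname{vol}K$ were computable. Given $m$, we could then find $j$ with
$$\operatorname{vol}K_j<\operatorname{vol}K+\operatorname{vol}B_{3m+1}.$$
If $m\notin\Sigma$, then $B_{3m+1}\subset K\subset K_j$. If $m\in\Sigma$, then $B_{3m+1}$ avoids $K$, so it cannot be contained in $K_j$. Since the inclusion $B_{3m+1}\subset K_j$ is decidable, $\Sigma$ would be decidable too. ∎

## 6. Proof of Theorem 1.4

Use the model of Section 3 with $\mathbb K=\mathbb R$, $\Sigma_2=\Sigma$ and $\Sigma_1=\Sigma_3=\emptyset$. Choose an integer $R$ such that $(-R,R)^2$ contains $X\cap\mathbb R^2$ and its image under $F_0$.

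Let $\chi:\mathbb R^2\to[0,1]$ be smooth and equal to $1$ near $X\cap\mathbb R^2$. Take its support in a neighborhood where $g_0,h_0$ are smooth and $F_0$ has values in $(-R,R)^2$. Let $\varphi:\mathbb R\to(-R,R)$ be smooth and equal to the identity near the zeros of $A$. The functions
$$g_1=\chi g_0+(1-\chi)\frac{\varphi(x)-x}{A(x)},\qquad h_1=\chi h_0+(1-\chi)\frac{\varphi(y)-y}{A(y)}$$
are smooth on $\mathbb R^2$. Substituting them in (3.1) gives the map
$$\chi F_0+(1-\chi)\big(\varphi(x),\varphi(y)\big),$$
which sends $[-R,R]^2$ into its interior by convexity.

Approximate $g_1,h_1$ in the $C^1$ norm on $[-R,R]^2$ by rational polynomials with the same values at the nodes (Remark 2.3). The resulting map $F$ still sends the square into itself, and it is $\varepsilon$-adapted over $\mathbb R$.

Let $U$ be the interior in $\mathbb R^2$ of the real part of the bidisk (M5), and let $R_m=B(s_0,2^{2^m})$. By Remark 3.4, $U$ contains $o$ and lies in its basin. By Proposition 3.3, the orbit of $R_m$ enters $U$ if $m\in\Sigma$. Otherwise it stays in the bidisks (M1)–(M4), which avoid $U$. A rational affine change of coordinates takes $[-R,R]^2$ to $[0,1]^2$. ∎
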